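\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Global solutions of focusing wave equations are bounded]{Boundedness of global solutions to focusing wave and Klein--Gordon equations up to the energy-critical power}
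\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing semilinear wave and Klein--Gordon equations on $\R^n$ and on smooth bounded domains, for all powers up to and including the $H^1$-critical one. No symmetry or smallness is assumed. We prove that the energy norm of a solution on a time interval is bounded in terms of its values at the two endpoints. It follows that every global solution is bounded in the energy space. This removes the restriction $p\le n/(n-2)$ from a theorem of Cazenave, and for the critical power it removes radial symmetry from a theorem of Duyckaerts, Kenig and Merle. It also follows that at a finite blow-up time the energy norm either stays bounded or tends to infinity. The main tool is a non-concentration estimate, derived from a divergence-free multiplier that acts outside a light cone and does not see the sign of the nonlinearity.
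\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the focusing equation
\begin{equation}\label{FWE}
\left.\begin{aligned}
\partial_t^2u-\Delta u+\mu u&=|u|^{p-1}u&&\text{in } I\times\Omega,\\
u&=0&&\text{on } I\times\partial\Omega,
\end{aligned}\qquad\right\}\tag{FWE}
\end{equation}
for a real function $u$ on a time interval $I$. Here $\Omega$ is $\R^n$ or a bounded domain with smooth boundary, $n\ge2$ and $\mu\ge0$. The exponent satisfies $1<p<\infty$, and $p\le p_*:=\frac{n+2}{n-2}$ if $n\ge3$. We work in one of two settings:
\begin{itemize}[leftmargin=2.5em]
\item[(H)] $\Omega$ is bounded or $\mu>0$, and $\cE:=H^1_0(\Omega)\times L^2(\Omega)$;
\item[(S)] $\Omega=\R^n$, $n\ge3$, $\mu=0$, $p=p_*$, and $\cE:=\dot H^1(\R^n)\times L^2(\R^n)$.
\end{itemize}
The conserved energy is
\[
E:=\int_\Omega e\dd x,\qquad e:=\frac{u_t^2+|\nabla u|^2}2-F(u),\qquad F(s):=\frac{|s|^{p+1}}{p+1}-\frac\mu2s^2 .
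\]
We measure the size of a solution by
\[
N(t):=\int_\Omega\bigl(u_t^2+|\nabla u|^2+\mu u^2+|u|^{p+1}\bigr)(t,x)\dd x .
\]
By the Sobolev and Poincar\'e inequalities, $N$ is bounded if and only if $(u,u_t)$ is bounded in $\cE$. The energy does not control $N$, and many solutions blow up in finite time. The question is whether $N$ can be unbounded for a solution that exists for all $t\ge0$. We show that it cannot, by proving
\begin{equation}\label{eq:two-point}
\max_{T_1\le t\le T_2}N(t)\le\Gamma\bigl(N(T_1)+N(T_2)\bigr)
\end{equation}
for every solution on $[T_1,T_2]$. The function $\Gamma$ is independent of the solution and of the interval.

\subsection*{Context}
The concavity method of Levine~\cite{Lev} bounds time averages of $N$ along a global solution. In setting (H), Cazenave~\cite{Caz} turned this into a uniform bound for $p\le\frac n{n-2}$ when $n\ge3$, and for a restricted range of $p$ when $n=2$. To our knowledge, the remaining subcritical powers have been open since then. Results are available at energies below or slightly above that of the ground state~\cite{PS,NS}, and for radial solutions of the damped equation~\cite{BRS}. For the semilinear heat equation, the corresponding bound holds for all subcritical powers by a theorem of Quittner~\cite{Qui}.

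In setting (S) with $n=3$, Duyckaerts, Kenig and Merle~\cite{DKM} showed that a global solution is bounded along a sequence of times. For radial solutions they proved soliton resolution. This gives boundedness of global solutions, and it shows that a finite time blow-up is either of type~I, with $N(t)\to\infty$, or of type~II, with $N$ bounded. Blow-up of type~II does occur~\cite{KST}. Without symmetry, boundedness is known below the ground state~\cite{KeM}, and it is a hypothesis in the sequential soliton resolution theorem of~\cite{DJKM}. Recent work on the nonradial dynamics includes~\cite{CHS}. We know of no earlier result that excludes, for general data, unbounded global solutions or blow-up with $\liminf N<\limsup N=\infty$.

Our strategy comes from the defocusing theory on bounded domains, as presented by Kunisch and Meinlschmidt~\cite[Sect.~3]{KM} following Burq, Lebeau and Planchon~\cite{BLP}. There, a bound on the normal derivative and a Morawetz identity on a light cone show that the solution cannot concentrate. The nonlinearity is then absorbed wherever a localized norm is small, and a covering argument finishes the proof. The first step uses the positivity of the energy flux, which fails for~\eqref{FWE}. We keep the scheme and replace the multiplier by one whose bulk term lives \emph{outside} the cone and contains no potential energy. The exterior of a cone has been used for other purposes in the channel of energy method~\cite{DKM} and in the Carleman estimates of~\cite{AS}. Monotone quantities inside a cone were used to study blow-up rates in~\cite{MZ,KSV}.

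The paper makes three contributions:
\begin{itemize}[leftmargin=1.15em]
\item We prove a non-concentration estimate at the scaling of the energy, which holds regardless of the sign of the nonlinearity (Proposition~\ref{prop:nonconc}).
\item We prove~\eqref{eq:two-point} in both settings and for all admissible $p$ (Theorem~\ref{thm:two-point}). The critical power needs an additional induction over scales.
\item We conclude that every global solution is bounded, with a bound that depends only on $N(0)$, and that every finite time blow-up is of type~I or of type~II (Theorem~\ref{thm:global}).
\end{itemize}

\subsection*{Overview}
Section~\ref{sec:mean} fixes the notion of solution and bounds time averages of $N$. Section~\ref{sec:nonconc} contains the multiplier and the non-concentration estimate. In Section~\ref{sec:uniform} we pass from averages to pointwise bounds, first for subcritical powers and then for the critical one. Two standard inequalities are collected in the appendix.

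\subsection*{Notation and conventions}
Functions on $\Omega$ are extended by zero to $\R^n$. We write $\partial u:=(u_t,\nabla u)$ and denote the norm of $L^2(\R^n)$ by $\|\cdot\|$. A cube $Q\subset\R^n$ has side length $\ell_Q$ and center $x_Q$, and $\av v_Q$ is the mean of $v$ over $Q$. The Hardy--Littlewood maximal operator is $\cM$. The constant implied in $A\lesssim B$ depends only on $n,p,\mu,\Omega$; any further dependence is shown by a subscript. Finally, we put
\[
\kappa:=\tfrac{n-2}2\quad\text{if }n\ge3,\qquad\kappa:=\tfrac1p\quad\text{if }n=2 .
\]

\section{Solutions and bounds in the mean}\label{sec:mean}

\begin{definition}[Solution]\label{def:sol}
A \emph{solution} on $I$ is a function $u$ with $(u,u_t)\in C(I;\cE)$ and $|u|^p\in L^1_{\mathrm{loc}}(I;L^2(\Omega))$ that satisfies~\eqref{FWE} in the sense of distributions.
\end{definition}

\begin{remark}\label{rem:class}
The integrability condition is automatic if $n=2$ or $p\le\frac n{n-2}$. For $n=3$, Strichartz estimates give a unique maximal solution in this class for all data in $\cE$; see~\cite{BLP,BSS} for bounded domains. For $p=5$ this is the Shatah--Struwe solution. The usual Strichartz solutions on $\R^4$ and $\R^5$ also belong to the class, and so do solutions in $C(I;H^2)$ in any dimension. Our main theorems extend to every function which, on compact intervals, is a limit of solutions in $C(I;\cE)$.
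\end{remark}

For a vector field $X=(X^0,X')$ on $\R\times\R^n$, define a quadratic form in $\xi=(\xi_0,\dots,\xi_n)$ by
\[
\pi_X[\xi]:=-\xi_0\,(\partial_tX\cdot\xi)+\sum_{j=1}^n\xi_j\,(\partial_jX\cdot\xi).
\]
We also set $L:=\frac12(|\nabla u|^2-u_t^2)-F(u)$ and $\dv X:=\partial_tX^0+\dv_xX'$. The outer normal of $\Omega$ is $\nu$.

\begin{lemma}[Multiplier identity]\label{lem:mult}
Let $u$ be a solution on $[t_1,t_2]$ and let $X$ be bounded and Lipschitz. Then
\begin{multline}\label{eq:mult}
\int_{t_1}^{t_2}\!\!\int_\Omega\bigl(\pi_X[\partial u]-L\dv X\bigr)
=-\Bigl[\int_\Omega X^0e+u_t\,X'\cdot\nabla u\Bigr]_{t_1}^{t_2}\\
+\frac12\int_{t_1}^{t_2}\!\!\int_{\partial\Omega}(X'\cdot\nu)\,|\partial_\nu u|^2 .
\end{multline}
In particular $E$ is conserved, and if $\Omega$ is bounded, then
\begin{equation}\label{eq:normal}
\int_{t_1}^{t_2}\!\!\int_{\partial\Omega}|\partial_\nu u|^2\lesssim N(t_1)+N(t_2)+\int_{t_1}^{t_2}N\dd t .
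\end{equation}
\end{lemma}

\begin{proof}
Write $Xu:=X\cdot\partial u$. For regular $u$ we have
\[
(u_{tt}-\Delta u-F'(u))Xu=\partial_t(u_tXu+X^0L)+\dv_x(X'L-\nabla u\,Xu)+\pi_X[\partial u]-L\dv X .
\]
Here $u_tXu+X^0L=X^0e+u_tX'\cdot\nabla u$. On $\partial\Omega$ we have $u=u_t=0$ and $\nabla u=\nu\,\partial_\nu u$. Integration gives~\eqref{eq:mult}.

A general solution solves the linear wave equation with right-hand side $F'(u)\in L^1L^2$. Approximate this right-hand side and the data by regular ones. The linear solutions converge in $C([t_1,t_2];\cE)$, and their normal derivatives converge in $L^2$ by hidden regularity~\cite{LLT}. So the identity for the linear equation holds for $u$, with source term $\iint F'(u)Xu$. The function $F(u)$ lies in $W^{1,1}$ and vanishes on the lateral boundary. We may therefore integrate this term by parts, which yields~\eqref{eq:mult}.

The choice $X=(1,0)$ gives conservation of energy. The choice $X=(0,Z(x))$ with a smooth extension $Z$ of $\nu$ gives~\eqref{eq:normal}.
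\end{proof}

The rest of this section is a variant of the concavity method in~\cite{Lev,Caz}. We use the distance to the initial state, so that $u$ need not be square integrable.

\begin{lemma}[Virial inequality]\label{lem:virial}
Let $u$ be a solution on $I$, let $T_1\in I$ and $N(T_1)\le M$ with $M\ge1$. Put $y(t):=\|u(t)-u(T_1)\|^2$. There are $c,C>0$, depending only on $p$, such that
\begin{equation}\label{eq:virial}
\tfrac12y''\ge(2+c)\|u_t\|^2+cN-CM\quad\text{on }I .
\end{equation}
\end{lemma}

\begin{proof}
Let $K:=\|u_t\|^2$, $G:=\|\nabla u\|^2+\mu\|u\|^2$ and $P:=\int|u|^{p+1}$. The equation shows that $y\in C^2(I)$. Together with Young's inequality it gives
\[
\tfrac12y''\ge K-(1+\eps)G+(1-\eps)P-C_\eps M .
\]
Add $\lambda\bigl(\frac12K+\frac12G-\frac1{p+1}P-E\bigr)=0$ with some $\lambda\in(2,p+1)$. For small $\eps$, the coefficient of $K$ then exceeds $2$, and those of $G$ and $P$ are positive. Since $|E|\le M$, the claim follows.
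\end{proof}

\begin{proposition}[Bounds in the mean]\label{prop:mean}
Let $M\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item If $u$ is a solution on $[0,\infty)$ with $N(0)\le M$, then $\liminf_{t\to\infty}N(t)\lesssim M$.
\item Let $u$ be a solution on $[T_1,T_2]$ with $N(T_1)+N(T_2)\le M$, and let $t_0\in(T_1,T_2)$. Put $d_0:=\frac13\min\{t_0-T_1,T_2-t_0\}$. Let $d:=d_0$ in setting \textup{(S)} and $d:=\min\{d_0,1\}$ in setting \textup{(H)}. Then
\[
\int_{t_0-2d}^{t_0+2d}N\dd t\lesssim Md .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $T_1=0$ and suppose that $cN\ge2CM$ for all large $t$. Then $y''\ge2CM$, so $y$ and $y'$ are eventually positive. From $y'^2\le4y\|u_t\|^2$ and~\eqref{eq:virial} we get $yy''\ge(1+\frac c2)y'^2$. Hence $y^{-c/2}$ is positive, concave and strictly decreasing on a half-line, which is impossible.

(ii) By time reversal we may assume $t_0-T_1\le T_2-t_0$. Let $\zeta:=\sqrt y$. Where $\zeta>0$, we have $|\zeta'|\le\|u_t\|$, and so $\zeta\zeta''\ge\zeta'^2-CM$. If $\zeta'$ exceeded both $\sqrt{CM}$ and $\sqrt M$ at some time, it would increase from then on. This would contradict $\|u_t(T_2)\|^2\le M$. Therefore $y(t)\lesssim M(t-T_1)^2$.

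We claim that $y\lesssim Md^2$ on $[t_0-3d,t_0+3d]$. If $d=d_0$, this follows from the last bound. Otherwise $d=1$ and we are in setting (H), where $y\lesssim N+M$. At an interior maximum of $y$, inequality~\eqref{eq:virial} gives $N\lesssim M$, and the same bound holds at both endpoints. This proves the claim.

Now multiply~\eqref{eq:virial} by $\chi((t-t_0)/d)$, where $0\le\chi\in C_c^\infty(-3,3)$ equals $1$ on $[-2,2]$, and integrate by parts twice.
\end{proof}

\section{Non-concentration}\label{sec:nonconc}

By Proposition~\ref{prop:mean}, it remains to bound $N$ at one time by its average over a neighborhood of that time. We thus assume from now on that $u$ is a solution on $[-2d,2d]$ with
\begin{equation}\label{A}
\int_{-2d}^{2d}N\dd t\le Md,\qquad M\ge1,\qquad d\le1\text{ in setting (H)},\tag{A}
\end{equation}
and we aim to bound $N(0)$ in terms of $M$. Choose $t_-\in(-2d,-d)$ and $t_+\in(d,2d)$ with $N(t_\pm)\le M$. Then
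\begin{equation}\label{eq:coarse}
|E|\le M,\qquad\|u(0)-u(t_+)\|^2\le2Md^2 .
\end{equation}

Let us first see where the classical argument stops, say for $n=3$. If $p\le3$, the quadratic part $N_2$ of $N$ satisfies $|N_2'|\lesssim N_2^{(p+1)/2}\lesssim N_2(1+N_2)$, so~\eqref{A} and Gronwall's lemma bound $N(0)$. If $3<p<5$, the local theory only guarantees that a peak of height $N$ lasts for a time of order $N^{-(p-1)/(5-p)}$. Such a peak need not be visible in~\eqref{A}. For $p=5$ there is no lower bound on its duration at all. We therefore need information at all small scales, and the following vector field provides it.

Let $\tau:=t/|x|$ and define
\[
X:=\Bigl(A(\tau),\,B(\tau)\frac x{|x|}\Bigr),\quad B(\tau):=(1-\tau^2)^{\frac{n-1}2},\quad A(\tau):=-(n-1)\int_0^\tau(1-s^2)^{\frac{n-3}2}\dd s
\]
for $|t|<|x|$. Extend $X$ by the constant $(A(\pm1),0)$ to the cone $\pm t\ge|x|$. For $n=3$ this is $X=-2\tau\,\partial_t+(1-\tau^2)\,\partial_{|x|}$ outside the cones. We write $\xi_{\mathrm{rad}}$ and $\xi_\perp$ for the radial and angular parts of $(\xi_1,\dots,\xi_n)$.

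\begin{lemma}[Exterior multiplier]\label{lem:field}
The field $X$ is bounded, lies in $W^{1,1}_{\mathrm{loc}}(\R^{1+n})$ and is divergence-free. The form $\pi_X$ vanishes for $|t|>|x|$, and for $|t|<|x|$,
\begin{equation}\label{eq:pi}
\pi_X[\xi]=\frac{(1-\tau^2)^{\frac{n-3}2}}{|x|}\Bigl((n-1)(\xi_0+\tau\xi_{\mathrm{rad}})^2+(1-\tau^2)|\xi_\perp|^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The field is continuous away from the origin and smooth off the light cone. Its derivatives are $O(|x|^{-1}(1-\tau^2)^{(n-3)/2})$ for $|t|<|x|$, hence locally integrable. So $X\in W^{1,1}_{\mathrm{loc}}$. We have $B'=\tau A'$ and $(1-\tau^2)A'=-(n-1)B$. Therefore
\begin{align*}
|x|\dv X&=A'-\tau B'+(n-1)B=0,\\
|x|\,\pi_X[\xi]&=-(\xi_0+\tau\xi_{\mathrm{rad}})(A'\xi_0+B'\xi_{\mathrm{rad}})+B|\xi_\perp|^2,
\end{align*}
and the second line equals $-A'(\xi_0+\tau\xi_{\mathrm{rad}})^2+B|\xi_\perp|^2$.
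\end{proof}

Since $\dv X=0$, the nonlinearity drops out of the left-hand side of~\eqref{eq:mult}. The form $\pi_X$ is degenerate, but an average over the vertex of the cone makes it definite.

\begin{proposition}[Non-concentration]\label{prop:nonconc}
Assume~\eqref{A}. For every $x_0\in\R^n$ and every cube $Q$,
\begin{align}
\int_{-d}^d\int_{\R^n}\pi_X(t,x-x_0)[\partial u(t,x)]\dd x\dd t&\lesssim M,\label{eq:bulk}\\
\int_{|t|<\min\{\ell_Q,d\}}\int_Q|\partial u|^2\dd x\dd t&\lesssim M\ell_Q .\label{eq:morrey}
\end{align}
\end{proposition}

\begin{proof}
Let $\varphi\ge0$ be a mollifier on $\R^{1+n}$ that is positive on the ball of radius $n+1$. Put $\varphi_\rho:=\rho^{-n-1}\varphi(\cdot/\rho)$ and $X_\rho:=X*\varphi_\rho$. This field is Lipschitz, divergence-free and bounded uniformly in $\rho$, and $\pi_{X_\rho}=\pi_X*\varphi_\rho\ge0$. Apply~\eqref{eq:mult} on $[t_-,t_+]$ to the translate of $X_\rho$ by $(0,x_0)$. The terms at $t_\pm$ are $O(M)$. So is the boundary term, by~\eqref{eq:normal} and $d\le1$. Hence
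\begin{equation}\label{eq:bulk-rho}
\int_{-d}^d\int_{\R^n}\pi_{X_\rho}(t,x-x_0)[\partial u]\dd x\dd t\lesssim M .
\end{equation}
Letting $\rho\to0$ and using Fatou's lemma gives~\eqref{eq:bulk}.

Next let $z\in[-1,1]\times[-\frac12,\frac12]^n$ and suppose that $\pi_{X_1}(z)[\xi]=0$. Then $\pi_X[\xi]$ vanishes at all points near the origin with $|t|<|x|$. Taking $t=0$ in~\eqref{eq:pi} shows that $\xi_0=0$ and that $(\xi_1,\dots,\xi_n)$ is parallel to every direction. As $n\ge2$, this forces $\xi=0$. By compactness and scaling,
\[
\pi_{X_\rho}[\xi]\gtrsim\rho^{-1}|\xi|^2\quad\text{on }[-\rho,\rho]\times[-\tfrac\rho2,\tfrac\rho2]^n .
\]
Now~\eqref{eq:bulk-rho} with $\rho=\ell_Q$ and $x_0=x_Q$ yields~\eqref{eq:morrey}.
\end{proof}

This has the following consequence at the single time $t=0$.

\begin{corollary}\label{cor:average}
Assume~\eqref{A}. For every cube $Q$,
\begin{equation}\label{eq:average}
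\av{|u(0)|}_Q\lesssim\sqrt M\,\ell_Q^{-\kappa}.
\end{equation}
\end{corollary}

\begin{proof}
Write $\ell=\ell_Q$. If $\ell>d/2$, then H\"older's inequality, Sobolev embedding and~\eqref{eq:coarse} give
\[
\av{|u(0)|}_Q\le\ell^{-\kappa}\|u(t_+)\|_{L^{n/\kappa}}+\ell^{-n/2}\|u(0)-u(t_+)\|\lesssim\sqrt M\,\ell^{-\kappa}.
\]
If $\ell\le d/2$, let $2Q$ be the concentric cube of twice the size. By Lemma~\ref{lem:trace} on $2Q$ and~\eqref{eq:morrey},
\[
\bigl|\av{|u(0)|}_Q-\av{|u(0)|}_{2Q}\bigr|\lesssim\sqrt M\,\ell^{1-n/2}\le\sqrt M\,\ell^{-\kappa}.
\]
Double the cube until its side exceeds $d/2$ and sum the geometric series.
\end{proof}

\section{Uniform bounds}\label{sec:uniform}

\subsection{Subcritical powers}
Below the critical power, Corollary~\ref{cor:average} is all that is needed.

\begin{proposition}\label{prop:subcritical}
Assume~\eqref{A}, and let $n=2$ or $p<p_*$. Then $N(0)\lesssim_M1$.
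\end{proposition}

\begin{proof}
We are in setting (H), so $\|u(0)\|^2\lesssim M$ by~\eqref{eq:coarse}. Lemma~\ref{lem:hedberg} and~\eqref{eq:average} give
\[
\int|u(0)|^{2+2/\kappa}\lesssim M^{1/\kappa}\|\nabla u(0)\|^2 .
\]
Since $2<p+1<2+2/\kappa$, we have $|s|^{p+1}\le\eps|s|^{2+2/\kappa}+C_\eps s^2$ for every $\eps>0$. A small $\eps$, depending on $M$, gives
\[
\int|u(0)|^{p+1}\le\tfrac12\|\nabla u(0)\|^2+C(M).
\]
Together with $E\le M$, this bounds $N(0)$.
\end{proof}

\subsection{The critical power}
Now let $n\ge3$ and $q:=p+1=\frac{2n}{n-2}$, so that $\kappa q=n$ and $q=2+2/\kappa$. We keep assumption~\eqref{A}. After enlarging $M$ by a fixed factor, we may suppose that \eqref{eq:bulk}, \eqref{eq:morrey} and~\eqref{eq:average} hold with constant one. By~\eqref{eq:morrey} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:short}
\Bigl\langle\int_{-s}^s|u_t|\dd t\Bigr\rangle_Q\le\sqrt{2\theta M}\,\ell_Q^{-\kappa}\qquad\text{if }0<\theta\le1\text{ and }s\le\min\{\theta\ell_Q,d\}.
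\end{equation}

The bound~\eqref{eq:average} limits the height of a concentration of $u(0)$, but not the number of them. We count them as follows.

\begin{definition}[Active cube]
Given $\eta\in(0,1)$, a dyadic cube $Q$ is \emph{active} if $\av{|u(0)|}_Q>\eta\,\ell_Q^{-\kappa}$. The set of active cubes is denoted by $\cA$.
\end{definition}

We first bound the number of large active cubes, and then the number of scales at which active cubes appear near a given point. The latter bound limits the number of generations in the induction that follows.

\begin{lemma}\label{lem:large}
The set $\cA$ is finite, and $\#\{Q\in\cA:\ell_Q>d/20\}\lesssim_{M,\eta}1$.
\end{lemma}

\begin{proof}
Let $v\in L^q(\R^n)$ and let $\mathcal B$ be the set of dyadic cubes with $\av{|v|}_Q>\eta\ell_Q^{-\kappa}$. If $x\in Q\in\mathcal B$, then $\ell_Q^{-n}\lesssim(\cM v(x)/\eta)^q$. Summing a geometric series, we obtain
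\[
\#\mathcal B=\int\sum_{x\in Q\in\mathcal B}\ell_Q^{-n}\dd x\lesssim\eta^{-q}\|v\|_{L^q}^q .
\]
With $v=u(0)$ this shows that $\cA$ is finite.

Put $w:=u(0)-u(t_+)$. An active cube satisfies $\av{|u(t_+)|}_Q>\frac\eta2\ell_Q^{-\kappa}$ or $\ell_Q^{-2}\int_Qw^2>\eta^2/4$. There are $O(\eta^{-q}M)$ cubes of the first kind. The number of cubes of the second kind with $\ell_Q>d/20$ is $O(\eta^{-2}d^{-2}\|w\|^2)$, and~\eqref{eq:coarse} bounds this by $O(\eta^{-2}M)$.
\end{proof}

\begin{lemma}[Few active scales]\label{lem:depth}
For $\Lambda>0$ there is an integer $J=J(M,\eta,\Lambda)$ with the following property. For every $x_0$, at most $J$ values $\ell\le d$ occur as the side length of an active cube $Q$ with $|x_Q-x_0|\le\Lambda\ell$.
\end{lemma}

\begin{proof}
We claim that there is $R=R(M,\eta,\Lambda)\ge2$ such that, for each of these values $\ell\le d/R$, the region
\[
\{(t,x):|t|<|x-x_0|,\ \ell/R\le|x-x_0|\le R\ell\}
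\]
contributes at least $1/R$ to the integral in~\eqref{eq:bulk}. A point lies in $O(\log R)$ of these regions, and only $O(\log R)$ dyadic values lie in $(d/R,d]$. So the claim implies the lemma.

Suppose that the claim fails for $R=2,3,\dots$. Rescale the counterexamples to $v_R(t,x):=\ell^\kappa u(\ell t,x_0+\ell x)$. The bounds \eqref{eq:morrey} and~\eqref{eq:average} are invariant under this scaling, and so is the integral of $\pi_X[\partial u]$. Hence a subsequence of $(v_R)$ converges weakly in $H^1_{\mathrm{loc}}(\R^{1+n})$ to some $v$, and the traces at $t=0$ converge in $L^1_{\mathrm{loc}}$. The limit satisfies \eqref{eq:morrey} and~\eqref{eq:average} with $d=\infty$, and
\[
\int_{|x|\le\Lambda+\sqrt n}|v(0,x)|\dd x\ge\eta .
\]

By weak lower semicontinuity, $\pi_X[\partial v]=0$ almost everywhere in $\{|t|<|x|\}$. In view of~\eqref{eq:pi}, the function $v$ is radial there and satisfies $|x|v_t+t\,\partial_{|x|}v=0$. Thus $v=V(|x|^2-t^2)$ in this region, with $V\in H^1_{\mathrm{loc}}(0,\infty)$. For every $\rho>0$, the substitution $\sigma=|x|^2-t^2$ gives
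\[
M\rho\gtrsim\int_{\rho<|x|<2\rho}\int_{|t|<|x|}4|x|^2\,V'(|x|^2-t^2)^2\dd t\dd x\gtrsim\rho^{n+1}\int_0^{\rho^2}V'(\sigma)^2\dd\sigma .
\]
Letting $\rho\to\infty$ shows that $V$ is constant. By~\eqref{eq:average} on large cubes, the constant is zero. So $v(0)=0$, a contradiction.
\end{proof}

The next step is a virial estimate on a time window whose length depends on $x$. Let $r:\R^n\to(0,d]$ be Lipschitz with $\inf r>0$. In the rest of this subsection we write $\tau:=t/r(x)$ and
\[
\Phi(\tau):=(1-|\tau|)_+^n,\qquad\phi(t,x):=\frac{\Phi(\tau)}{r(x)} .
\]
We define
\begin{gather*}
\sS[r]:=\iint\phi\,\bigl(|\partial u|^2+\mu u^2+|u|^q\bigr)\dd x\dd t,\\
\cA(r):=\{Q\in\cA:r(x_Q)\le10\ell_Q\}.
\end{gather*}
The point of the following result is that active cubes much smaller than the window do not appear on the right-hand side.

\begin{proposition}[Variable window]\label{prop:window}
There are $\delta\in(0,n^{-1/2}]$ and $\eta\in(0,1)$, depending on $M$ but not on $u$ or $d$, such that
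\[
\sS[r]\lesssim M\bigl(1+\#\cA(r)\bigr)
\]
whenever $r$ has Lipschitz constant at most $\delta$.
\end{proposition}

\begin{proof}
We choose small parameters in the order $\gamma,\eps,\beta,\delta,\eta$. The constants $C$ and the implied constants in this proof depend on none of them. Given $\gamma,\eps\in(0,1)$, we set
\begin{equation}\label{eq:param}
\theta:=\frac{\eps^2}{2M},\qquad\beta:=\eps\Bigl(\frac\theta2\Bigr)^\kappa,\qquad\delta:=\min\Bigl\{\gamma\beta^{1/\kappa},\frac\theta{2\sqrt n}\Bigr\},
\end{equation}
and we require $\eta\le\eps$. Let $\sK,\sG,\sP$ be the integrals of $u_t^2$, $|\nabla u|^2+\mu u^2$ and $|u|^q$ against $\phi$. Their sum $\sS=\sS[r]$ is finite. We split $|u|=h+U$ with
\[
a(x):=\beta r(x)^{-\kappa},\qquad h:=(|u|-a)_+,\qquad U:=\min\{|u|,a\}.
\]
Since $|\nabla a|\le\kappa\delta a/r=\kappa\delta\beta^{-1/\kappa}a^{q/2}$, we have
\begin{equation}\label{eq:grad-a}
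|\nabla a|\le\kappa\gamma|u|^{q/2}\quad\text{where }h>0,\qquad|\partial h|+|\partial U|\lesssim|\partial u|+|u|^{q/2}.
\end{equation}

\textbf{Step 1}: \emph{Energy and virial identities.}
Apply~\eqref{eq:mult} on $[-d,d]$ to the field with $X^0=\int_{-1}^{t/r(x)}\Phi$ and $X'=0$. This gives
\[
\iint\phi\,(e+\tau u_t\nabla r\cdot\nabla u)=E\int\Phi,
\]
and consequently
\begin{equation}\label{eq:window-energy}
\frac n{n-2}(\sK+\sG)\le\sP+q(M+\gamma\sS).
\end{equation}

Next, test~\eqref{FWE} with $\phi h\sgn u$. This function lies in $H^1\cap L^q$, has compact support in time and vanishes on the lateral boundary. Put
\[
\sK_h:=\iint\phi h_t^2,\qquad Y:=\iint_{|\tau|<1}(1-|\tau|)^{n-2}\frac{h^2}{r^3},\qquad Y_0:=\int\frac{h(0)^2}{r^2}\dd x .
\]
We have $|\phi_t|=n(1-|\tau|)_+^{n-1}r^{-2}$ and $|\nabla\phi|\le(n+1)\delta(1-|\tau|)_+^{n-1}r^{-2}$. With~\eqref{eq:grad-a} and the Cauchy--Schwarz inequality, we find
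\[
\iint\phi|u|^{q-1}h\le\sG-\sK_h+\kappa\gamma\sqrt{\sG\sP}+n\sqrt{Y\sK_h}+(n+1)\delta\sqrt{Y\sG}.
\]
Integration by parts in $t$ over $(-r,0)$ and $(0,r)$ shows $Y\le\frac2{n-1}(Y_0+\sqrt{Y\sK_h})$. Hence $\sqrt Y\le\frac2{n-1}\sqrt{\sK_h}+\sqrt{Y_0}$. Moreover, $\sK_h\le\sK$ and
\[
|u|^q=|u|^{q-1}h+|u|^{q-1}U\le|u|^{q-1}h+\gamma|u|^q+\gamma^{1-q}U^q .
\]
Writing $\sP_0:=\iint\phi U^q$, we arrive at
\begin{equation}\label{eq:window-virial}
\sP\le\frac{n+1}{n-1}(\sK+\sG)+C\gamma\sS+C\gamma^{-1}Y_0+\gamma^{1-q}\sP_0 .
\end{equation}
Now $\frac{n+1}{n-1}<\frac n{n-2}$. So we can fix $\gamma$, depending only on $n$, such that \eqref{eq:window-energy} and~\eqref{eq:window-virial} imply
\begin{equation}\label{eq:step1}
\sS\lesssim M+\sP_0+Y_0 .
\end{equation}

\textbf{Step 2}: \emph{Estimate of $\sP_0$.}
Let $U_\tau(x):=U(\tau r(x),x)$ for $|\tau|<1$. The map $(\tau,x)\mapsto(\tau r(x),x)$ is bi-Lipschitz, so $U_\tau\in H^1_{\mathrm{loc}}$ for almost every $\tau$. By~\eqref{eq:grad-a},
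\[
\sP_0=\int\Phi(\tau)\int U_\tau^q\dd x\dd\tau,\qquad\int\Phi(\tau)\|\nabla U_\tau\|^2\dd\tau\lesssim\sS .
\]
We apply Lemma~\ref{lem:hedberg} to $U_\tau$ with $\lambda=2\eps$. Let $U_\tau(x)>0$, let $Q=Q(x)$ be the cube from that lemma, and write $\ell=\ell_Q$. From $4\eps\ell^{-\kappa}\le U_\tau(x)\le\beta r(x)^{-\kappa}$ and~\eqref{eq:param} we get $r(x)\le\theta\ell/2$. Hence $r\le\theta\ell$ on all of $Q$.

If $Q$ is not active, then~\eqref{eq:short} with $s=\sup_Qr$ gives
\[
\av{U_\tau}_Q\le\bigl(\eta+\sqrt{2\theta M}\bigr)\ell^{-\kappa}\le2\eps\ell^{-\kappa},
\]
so $x$ belongs to the set $\mathcal G$ of the lemma. If $Q$ is active, then $Q\in\cA(r)$ and $U_\tau(x)^q\lesssim\ell^{-n}$. Integrating over $x$ and $\tau$ yields
\begin{equation}\label{eq:step2}
\sP_0\lesssim\eps^{q-2}\sS+\#\cA(r).
\end{equation}

\textbf{Step 3}: \emph{Estimate of $Y_0$.}
The maximal dyadic cubes $Q$ with $4\ell_Q\le\inf_Qr$ form a partition of $\R^n$. Fix one of them and write $\ell=\ell_Q$. By maximality and the choice of $\delta$, we have $4\ell\le r\le10\ell$ on $Q$. In particular $\phi\gtrsim1/\ell$ on $Z:=(-\ell,\ell)\times Q$.

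If $Q$ is active, then $Q\in\cA(r)$. Lemma~\ref{lem:trace}, \eqref{eq:morrey} and~\eqref{eq:average} give $\ell^{-2}\int_Qu(0)^2\lesssim M$.

If $Q$ is not active, then by Chebyshev's inequality $h(0)$ vanishes outside a subset of $Q$ of relative measure $\sigma\lesssim\eta/\beta$. H\"older's inequality and Lemma~\ref{lem:trace} show
\[
\av{h(0)^2}_Q^{1/2}\le\sigma^{\frac1{2n}}\Bigl(C\ell^{\frac{1-n}2}\|\partial h\|_{L^2(Z)}+\av{h(0)^2}_Q^{1/2}\Bigr).
\]
If $\eta/\beta$ is small, the last term can be absorbed, and
\[
\ell^{-2}\int_Qh(0)^2\lesssim(\eta/\beta)^{1/n}\iint_Z\phi\,|\partial h|^2 .
\]
Summing over the partition and using~\eqref{eq:grad-a}, we obtain
\begin{equation}\label{eq:step3}
Y_0\lesssim(\eta/\beta)^{1/n}\sS+M\,\#\cA(r).
\end{equation}

Finally, insert \eqref{eq:step2} and~\eqref{eq:step3} into~\eqref{eq:step1}. Choosing first $\eps$ and then $\eta$ small, we absorb the terms containing $\sS$.
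\end{proof}

We now shrink the window in a bounded number of steps. At each step, the active cubes already counted control the next generation.

\begin{proposition}\label{prop:critical}
Assume~\eqref{A}, and let $n\ge3$ and $p=p_*$. Then $N(0)\lesssim_M1$.
\end{proposition}

\begin{proof}
Take $\delta$ and $\eta$ from Proposition~\ref{prop:window}. Since $\cA$ is finite, we can fix $r_*\in(0,d]$ smaller than the side of every active cube. Let $\cA_0:=\{Q\in\cA:\ell_Q\le d/20\}$, and define recursively
\begin{align*}
r_j(x)&:=\max\Bigl\{r_*,\ \max_{Q\in\cA_j}\bigl(20\ell_Q-\delta|x-x_Q|\bigr)\Bigr\},\\
\cA_{j+1}&:=\{Q\in\cA_j:r_j(x_Q)>20\ell_Q\}.
\end{align*}
Each $r_j$ is $\delta$-Lipschitz with values in $[r_*,d]$. Put $b_j:=1+\#(\cA\setminus\cA_j)$. By Lemma~\ref{lem:large}, $b_0\lesssim_M1$.

\textbf{Step 1}: \emph{$b_{j+1}\lesssim_Mb_j$.}
Every $Q\in\cA_j$ has $r_j(x_Q)\ge20\ell_Q$, so it does not belong to $\cA(r_j)$. Proposition~\ref{prop:window} therefore gives $\sS[r_j]\lesssim Mb_j$.

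Let $Q\in\cA_j\setminus\cA_{j+1}$. Then $r_j(x_Q)=20\ell_Q$, and so $19\ell_Q\le r_j\le21\ell_Q$ on $Q$. It follows that these dyadic cubes are pairwise disjoint. For $|t|\le\eta^2\ell_Q/(8M)$, estimate~\eqref{eq:short} shows $\av{|u(t)|}_Q\ge\frac\eta2\ell_Q^{-\kappa}$, hence $\int_Q|u(t)|^q\ge(\eta/2)^q$. Each such cube thus contributes an amount $\gtrsim\eta^{q+2}/M$ to $\sS[r_j]$. Consequently $b_{j+1}-b_j\lesssim_Mb_j$.

\textbf{Step 2}: \emph{The recursion stops.}
If $Q\in\cA_{i+1}$, there is $Q'\in\cA_i$ with $20\ell_{Q'}-\delta|x_Q-x_{Q'}|>20\ell_Q$. This means that $\ell_{Q'}\ge2\ell_Q$ and $|x_Q-x_{Q'}|\le20\ell_{Q'}/\delta$. Starting from $Q\in\cA_j$ and iterating, we find $j+1$ active cubes $Q''$ of distinct sizes with $|x_Q-x_{Q''}|\le40\ell_{Q''}/\delta$. By Lemma~\ref{lem:depth} with $\Lambda=40/\delta$, the set $\cA_J$ is empty for some $J$ depending only on $M$.

The two steps give $\#\cA\le b_J\lesssim_M1$. Proposition~\ref{prop:window} now shows $\sS[\rho]\lesssim_M1$ for every constant $\rho\in(0,d]$. As $\rho\to0$, the left-hand side tends to $N(0)\int\Phi$.
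\end{proof}

\subsection{Global solutions and blow-up}
We can now state and prove the main results. They hold in both settings (H) and (S), for all admissible $n$ and $p$.

\begin{theorem}[Two-point bound]\label{thm:two-point}
There is a nondecreasing function $\Gamma:[0,\infty)\to[0,\infty)$, depending only on $n,p,\mu,\Omega$, such that every solution of~\eqref{FWE} on a compact interval $[T_1,T_2]$ satisfies~\eqref{eq:two-point}.
\end{theorem}

\begin{proof}
Let $N(T_1)+N(T_2)\le M$ with $M\ge1$, and let $t_0\in(T_1,T_2)$. By Proposition~\ref{prop:mean}(ii), the translate $u(t_0+\cdot)$ satisfies~\eqref{A} with a fixed multiple of $M$. Propositions~\ref{prop:subcritical} and~\ref{prop:critical} give $N(t_0)\lesssim_M1$.
\end{proof}

\begin{theorem}[Boundedness and dichotomy]\label{thm:global}
Let $u$ be a solution of~\eqref{FWE} on $[0,T^\bullet)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
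\item If $T^\bullet=\infty$, then $(u,u_t)$ is bounded in $\cE$. More precisely, there is $C=C(p)$ such that
\[
\sup_{t\ge0}N(t)\le\Gamma\bigl(C(1+N(0))\bigr).
\]
\item If $T^\bullet<\infty$, then either $(u,u_t)$ is bounded in $\cE$ on $[0,T^\bullet)$, or its norm tends to infinity as $t\nearrow T^\bullet$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $N(t_k)$ is bounded along some sequence $t_k\nearrow T^\bullet$, then Theorem~\ref{thm:two-point} on the intervals $[0,t_k]$ bounds $N$ on $[0,T^\bullet)$. This proves (ii). If $T^\bullet=\infty$, Proposition~\ref{prop:mean}(i) and its proof supply such a sequence with $N(t_k)\le C(p)(1+N(0))$. This proves (i).
\end{proof}

\begin{remark}
In setting (S) with $3\le n\le5$, the theorem of~\cite{DJKM} assumes that the solution is bounded in $\cE$. It now applies to every global solution. Along a sequence of times, each global solution is therefore the sum of a free wave, finitely many decoupled solitons, and an error that tends to zero in $\cE$.

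For $n=3$ and $p<5$, the data of forward global solutions form a closed subset of $\cE$. Indeed, by continuous dependence a limit of such solutions inherits the bound in Theorem~\ref{thm:global}(i), and a bounded solution of the subcritical equation can be continued.
\end{remark}

\begin{remark}
For subcritical powers the proof gives a polynomial $\Gamma$. For $p=p_*$ it gives no explicit function, because Lemma~\ref{lem:depth} is proved by compactness. We make no claim about boundedness for $p>p_*$.
\end{remark}

\appendix
\section{Auxiliary results}

The first inequality combines the trace theorem with Poincar\'e's inequality.

\begin{lemma}\label{lem:trace}
Let $Q$ be a cube of side $\ell$, let $Z:=(-\ell,\ell)\times Q$ and $s:=\frac{2n}{n-1}$. For $g\in H^1(Z)$,
\[
\bigl\langle|g(0)-\av{g(0)}_Q|^s\bigr\rangle_Q^{1/s}\lesssim\ell^{\frac{1-n}2}\|\partial g\|_{L^2(Z)} .
\]
\end{lemma}

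\begin{proof}
By scaling, let $\ell=1$. The trace at $t=0$ maps $H^1(Z)$ into $H^{1/2}(Q)\hookrightarrow L^s(Q)$. Apply this to $g$ minus its mean over $Z$, and use Poincar\'e's inequality.
\end{proof}

The second is a localized refined Sobolev inequality, proved by Hedberg's argument~\cite{Hed}.

\begin{lemma}\label{lem:hedberg}
Let $0\le v\in H^1_{\mathrm{loc}}(\R^n)$ with $\nabla v\in L^2$, and let $\lambda>0$. If $v(x)>0$, let $Q(x)$ be the dyadic cube containing $x$ whose side $\ell$ satisfies
\[
2\lambda\ell^{-\kappa}\le v(x)<2^{1+\kappa}\lambda\ell^{-\kappa}.
\]
Let $\mathcal G$ be the set of those $x$ for which $\av v_{Q(x)}\le\lambda\ell^{-\kappa}$. Then
\[
\int_{\mathcal G}v^{2+2/\kappa}\dd x\lesssim\lambda^{2/\kappa}\|\nabla v\|^2 .
\]
\end{lemma}

\begin{proof}
For almost every $x\in\mathcal G$, Poincar\'e's inequality on the dyadic cubes shrinking to $x$ gives
\[
\tfrac12v(x)\le v(x)-\av v_{Q(x)}\lesssim\ell\,\cM(|\nabla v|)(x).
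\]
Since $\ell\lesssim(\lambda/v(x))^{1/\kappa}$, it follows that $v^{1+1/\kappa}\lesssim\lambda^{1/\kappa}\cM(|\nabla v|)$ on $\mathcal G$. Square this and use the boundedness of $\cM$ on $L^2$.
\end{proof}

\end{document}
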